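\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ap}{\mathcal{A}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Ppr}{{\mathcal{P}^{\operatorname{pr}}}}
\newcommand{\Pth}{{\mathcal{P}^{\operatorname{th}}}}
\newcommand{\mass}{\mathfrak{m}}

\title{The growth of prime components in Apollonian circle packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A prime component of an integral Apollonian circle packing is a maximal tangency-connected set of circles of odd prime curvature. We determine its growth up to powers of a logarithm. The number of its circles of curvature at most $X$ lies between $X(\log X)^{c-1}$ and $X(\log X)^{B}$, for absolute constants $B,c>0$, whereas a bounded packing has about $X^{1.3056\ldots}$ circles in this range. The lower bound, with its analogue for thickened components, proves a conjecture of Friedlander, Fuchs, Harris, Hsu, Rickards, Sanden, Schindler and Stange. The upper bound combines expansion in $\SL_2(\ZZ[i]/q)$ with an entropy argument for sieving long chains of primes.
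\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Start with four mutually tangent circles, inscribe a circle in each curvilinear triangle between them, and repeat forever. The result is an Apollonian circle packing. We consider packings whose curvatures are integers with no common factor. A bounded packing has $\asymp X^{\delta}$ circles of curvature at most $X$, where $\delta=1.3056\ldots$ \cite{KO}. Almost every integer allowed by congruences is a curvature \cite{BK}, although in many packings infinitely many are not \cite{HKRS}.

Sarnak \cite{Sar} noticed that the circles of prime curvature link up into infinite trees. Friedlander, Fuchs, Harris, Hsu, Rickards, Sanden, Schindler and Stange \cite{F+} began the systematic study of these trees, with two definitions.
\begin{itemize}
\item A \emph{prime component} $\Ppr$ is a connected component of the tangency graph on the circles of odd prime curvature.
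\item The \emph{thickened prime component} $\Pth$ consists of $\Ppr$ and all circles that touch it.
\end{itemize}
Let $C_\Ppr(X)$ and $C_\Pth(X)$ count the circles of curvature at most $X$ in these sets.

\begin{conjecture}[\cite{F+}]\label{conj}
As $X\to\infty$, both $C_\Ppr(X)/\pi(X)$ and $C_\Pth(X)/X$ tend to infinity.
\end{conjecture}

Computations up to $10^{12}$ in \cite{F+} suggest that both ratios grow like a power of $\log X$, with exponent near $0.47$. The best published bounds we know of are far from this:
\[
\frac{X}{(\log X)^{3/2}}\ll C_\Ppr(X)\ll \frac{X^{\delta}}{\log X}.
\]
The lower bound counts the prime neighbours of one circle \cite{F+,FHRSS}. The upper bound counts all prime circles of the packing \cite{KO}. We prove that both ratios do lie between two positive powers of $\log X$.

\begin{theorem}\label{thm:main}
There are absolute constants $B,c>0$ such that, for every prime component of every primitive integral Apollonian packing and all large $X$,
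\[
X(\log X)^{c-1}\ll C_\Ppr(X)\ll X(\log X)^{B},\qquad
X(\log X)^{c}\ll C_\Pth(X)\ll X(\log X)^{B}.
\]
The upper bounds hold for all $X\ge2$ with absolute implied constants. In particular, Conjecture~\ref{conj} is true.
\end{theorem}

The theorem is unconditional. We make no attempt to optimize $B$ or $c$, and we do not show that an exact logarithmic exponent exists.

\subsection{The upper bound}
This is the main part of the paper. A path in a prime component is a sequence of steps from one prime circle to the next. About $e^u$ steps multiply the curvature by about $e^u$, and an upper bound sieve shows that a proportion $O(1/u)$ of them reach a prime. Iterating this is useless for two reasons: the sieve says nothing for bounded $u$, and $\sum 1/u$ diverges.

For the short steps we keep only coprimality to a fixed modulus. Ford, Konyagin and Luca \cite{FKL} used this relaxation to get a bound $x^{1+o(1)}$ for chains of primes with $p_{j+1}\equiv1\pmod{p_j}$. They estimate the resulting transfer matrix by computing its row sums. We instead use the Bourgain--Gamburd method \cite{BG}, in the form due to Varj\'u \cite{Var}. The words that survive one sieve, if numerous, expand so well that a second sieve removes almost all of their concatenations.

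A fixed modulus cannot give logarithmic precision, so the long steps need a different idea. Outside an exceptional set of starting points, of density $e^{-u/4}$, a step can be sieved far beyond its own length, and $1/u$ improves to $u^{-11/10}$. A prime component is so sparse that it might lie inside this exceptional set. An entropy argument shows that steering into the exceptional set costs the preceding steps more than it gains. This use of the chain rule is in the spirit of Tao's entropy decrement argument \cite{Tao}.

\subsection{The lower bound}
We show that the sum of reciprocal curvatures over a suitable part of the component doubles when $X$ is replaced by a fixed power of $X$. The primes come from the problem of Hardy and Littlewood on shifted primes that are sums of two squares, treated by Hooley \cite{Hoo} and Linnik, in the uniform version of Assing, Blomer and Li \cite{ABL}. We combine it with a second moment over Sarnak's quadratic forms, following the approach of \cite{BF,Bou,F+}.

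\subsection{Paper structure}
Section~\ref{sec:back} contains background, and Section~\ref{sec:exp} the expansion estimate. Section~\ref{sec:paths} describes paths in a component and handles short steps. Section~\ref{sec:long} handles long steps, and Section~\ref{sec:upper} completes the upper bound. Section~\ref{sec:lower} proves the lower bound. Implied constants, and constants called $C$, are absolute unless we say otherwise.

\section{Background}\label{sec:back}

\subsection{Words in the Apollonian group}
We use the following facts from \cite{GLMWY}. The curvatures $v=(v_1,\dots,v_4)$ of four mutually tangent circles satisfy
\[
Q(v):=2\textstyle\sum v_i^2-\big(\sum v_i\big)^2=0.
\]
The $i$th \emph{swap} replaces $v_i$ by $2\sum_{j\ne i}v_j-v_i$. The swaps generate the Apollonian group $\Ap$, a free product of four groups of order two. We write its elements as reduced words in the letters $1,2,3,4$, and $v\cdot w$ is the result of performing the swaps from left to right. The words that omit $k$ form a subgroup $\Ap_k$. A word is \emph{alternating} if it uses at most two letters.

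The quadruples of mutually tangent circles in a packing form a tree, indexed by reduced words starting from the root quadruple. Each circle outside the root is \emph{born} at the last letter of a unique word, and it has the largest curvature in that quadruple. Two curvatures in each quadruple are odd, and swaps preserve parity. We put the odd ones in positions $1$ and $2$, and call these two letters \emph{odd} and the other two \emph{even}. In the strip packing, a prime component lies in a gap bounded by a line and two unit circles. There we choose a root containing these three, and use only words that begin by swapping out the other line.

Let $\|w\|$ be one quarter of the sum of the coordinates of $(1,1,1,1)\cdot w$. The lines on which $Q<0$ form hyperbolic $3$-space, and the swaps are reflections in four pairwise tangent planes. Then $\|w\|$ is the hyperbolic cosine of the distance by which $w$ moves $(1,1,1,1)$. A cut $w=w'w''$ of a reduced word is \emph{clean} unless the four letters around it have the form $ij\,|\,ij$.

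\begin{lemma}\label{lem:words}
\begin{enumerate}
\item We have $\|w^{-1}\|=\|w\|$ and $\|ww'\|\le2\|w\|\|w'\|$. A subword of $w$ has norm at most $\|w\|$. The circle born at $w$ has curvature $\gg\|w\|$.
\item There is $\kappa\in(0,1)$ with $\|w'w''\|\ge\kappa\|w'\|\|w''\|$ at every clean cut.
\item There are $O(U^\delta)$ words of norm at most $U$. Of these, $O(U)$ omit a letter, $O(U^{1/2})$ are alternating, and $O(U^{11/12})$ have more than $U^{1/4}$ letters.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first two claims follow from the geometric description. Just after swap $i$, let $2e_0$ be the increase it caused, and put $e_j=2(v_k+v_l)$ for $\{i,j,k,l\}=\{1,2,3,4\}$. A further swap $j$ replaces these four numbers by
\[
e_0+e_j,\quad e_j,\quad 2e_0+e_j+e_k,\quad 2e_0+e_j+e_l .
\]
Starting from $(1,1,1,1)$ they stay positive. So norms increase along prefixes, and by inversion along suffixes. After two swaps the four numbers are at most $12$ if we start from $(1,1,1,1)$, and at least $2$ if we start from the root. The recursion has nonnegative coefficients, so the last claim follows.

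(2) The geodesic realizing $\|w\|$ crosses one reflecting wall for each letter, in order. If three consecutive letters are distinct, the first and third walls are at distance $\operatorname{arccosh}3$. The geodesic then passes within $O(1)$ of their common perpendicular, and so within $O(1)$ of the centres of the two chambers between them. A clean cut lies inside such a triple or within one letter of an end. This proves (2). It also shows that $w$ contains $O(\log2\|w\|)$ such triples.

(3) The first bound follows from \cite{KO}, and the second from Section~\ref{sec:spin} below. An alternating word with $n$ letters has norm $\asymp n^2$, which gives the third. A word with more than $U^{1/4}$ letters contains a maximal alternating subword of length $n\gg U^{1/4}/\log U$, and the cuts at its ends are clean. Since $\delta<1.32$, the number of such words is
\[
\ll\sum_{n\gg U^{1/4}/\log U}(U/n^2)^{1.32}\ll U^{0.91}(\log U)^2.\qedhere
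\]
\end{proof}

\subsection{Quadratic forms and reduction}\label{sec:spin}
For $v=(a,b,c,d)$ put $t=(a+b+d-c)/2$ and
\[
M_v=\begin{pmatrix}a+b&t+ia\\ t-ia&a+d\end{pmatrix},\qquad\text{so that } \det M_v=-Q(v)/4 .
\]
The real part of $M_v$ is Sarnak's binary form $f$. The curvatures tangent to the first circle are the values $f(x,y)-a$ at coprime pairs $\pm(x,y)$ \cite{Sar}. The four swaps act by $M\mapsto n^*\overline{M}n$, where $n$ is respectively
\[
\begin{pmatrix}1-2i&2\\-2&-1-2i\end{pmatrix},\quad
\begin{pmatrix}-1&0\\2&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\begin{pmatrix}1&2\\0&-1\end{pmatrix}.
\]
So a word $w$ of even length acts by $M\mapsto g^*Mg$ for some $\pm g\in\Gamma:=\SL_2(\ZZ[i])$, whose operator norm satisfies $|g|^2\asymp\|w\|$. The words of even length in $\Ap_1$ correspond to the principal congruence subgroup of level $2$ in $\SL_2(\ZZ)$. The groups $\Ap_k$ are permuted by permuting coordinates.

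For an odd prime $p$, let $\Omega_p$ be the quadric $Q=0$ in $\mathbb P^3(\FF_p)$. It has $(p+1)^2$ or $p^2+1$ points. For odd squarefree $q$ put $\Omega_q=\prod_{p\mid q}\Omega_p$, with the uniform probability measure. Every quadruple of a primitive packing reduces to a point of $\Omega_q$. We write $\rho(w)F(x)=F(x\cdot w)$, and $\rho(S)=\sum_{w\in S}\rho(w)$ for a set $S$ of words.

The conic $x_k=0$ in $\Omega_p$ has $p+1$ points. The classification of binary forms over $\FF_p$ shows that $\Ap_k$ has two orbits on $\Omega_p$, namely this conic and its complement. Its orbits on $\Omega_q$ are products of these, and they do not change on passing to a congruence subgroup of level prime to $q$. The conics $x_1=0$ and $x_2=0$ meet in one point. Hence, for $\{k,k'\}=\{1,2\}$,
\begin{equation}\label{eq:density}
x_{k'}=0\ \text{ has probability }\ 1/(p\pm1)\ \text{ on each orbit of }\Ap_k\text{ in }\Omega_p .
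\end{equation}

A function on $\Omega_q$ has \emph{level} $D$ if it is a sum of functions that each factor through some $\Omega_d$ with $d\le D$. These functions form a space of dimension at most $\sum_{d\le D}d^3\le D^4$, whose reproducing kernel is constant on the diagonal. So they satisfy
\begin{equation}\label{eq:level}
\|F\|_\infty\le D^2\|F\|_2\le D^4\|F\|_1 .
\end{equation}

\begin{lemma}\label{lem:selberg}
For each $k$ and $u\ge1$ there is a probability measure $\mu$ on $\Ap_k$ with the following properties. First, $\mu(h)\gg e^{-u}$ whenever $\|h\|<e^{u+1}$. Second, in any unitary representation of $\Ap_k$ that is trivial on a congruence subgroup, the operator $T$ defined by $\mu$ and the projection $\Pi$ onto the invariant vectors satisfy $\|T-\Pi\|\ll e^{-u/4}$.
\end{lemma}

\begin{proof}
The group $\Ap_k$ acts on the hyperbolic plane with an ideal triangle as fundamental domain. Fix a small disc in this triangle. Let $\omega(h)$ be the measure of the set of pairs $\xi,\xi'$ in the disc with $\operatorname{dist}(\xi,\xi'h)\le u+C$. The operator defined by $\omega$ is a compression of the operator that integrates over balls of radius $u+C$ on a congruence surface. The latter has eigenvalue $\asymp e^u$ on constants. It has norm $O(e^{3u/4})$ on their complement, by Selberg's bound $\lambda_1\ge3/16$ \cite{Sel}. So $\omega$ has mass $\asymp e^u$, and we normalize it.
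\end{proof}

\subsection{Sieve weights}\label{sec:sieve}
For a set $\mathcal R$ of odd primes up to $Z$ we use the standard majorant $\nu(n)=\sum_{d\mid n}\lambda_d$ of \cite[Lemma 6.3]{IK}. Here $|\lambda_d|\le1$, and $d\le Z^2$ runs over squarefree products of primes in $\mathcal R$. We have $\nu\ge0$, and $\nu(n)\ge1$ if no prime of $\mathcal R$ divides $n$. For every multiplicative $g$ with $0\le g(p)\le1/(p-1)$,
\[
\sum_d\lambda_dg(d)\ll\prod_{p\in\mathcal R}(1-g(p)).
\]

\section{Expansion for large sets of words}\label{sec:exp}

We need a spectral gap that saves a power of the size of the generating set. We use the following flattening theorem of Varj\'u \cite[Theorem 3 and Section 4.1]{Var}. Let $G=\SL_2(\ZZ[i]/I)$, with $I$ a squarefree ideal having only large prime factors. For each $\epsilon>0$ there is $\epsilon'>0$, independent of $I$, such that a probability measure $\nu$ on $G$ with
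\[
\|\nu\|_2>|G|^{-1/2+\epsilon},\qquad \nu(gH)<[G:H]^{-\epsilon}\ \text{ for all $g\in G$ and proper }H<G
\]
satisfies $\|\nu*\nu\|_2\ll_\epsilon\|\nu\|_2^{1+\epsilon'}$. These norms are for counting measure.

Write $\reg$ for the regular representation of $\Gamma$. Circles on the Riemann sphere correspond to lines spanned by vectors $D\in\mathbb R^4$ with $Q(D)>0$.

\begin{proposition}\label{prop:BG}
For each $\eta>0$ there is $\eta'>0$ such that the following holds for large $U$. Let $\mu$ be a probability measure on $\{g\in\Gamma:|g|\le U\}$ with $\|\reg(\mu)\|\le U^{-\eta}$. Let $q$ be a product of distinct primes $p\equiv1\pmod 4$, all large in terms of $U$.
\begin{enumerate}
\item If $I$ is an ideal of norm $q$, then $\|\pi(\mu)\|\le U^{-\eta'}$ for every nontrivial irreducible representation $\pi$ of $\SL_2(\ZZ[i]/I)$.
\item Suppose also that, for any two circles, the elements taking the first to the second have mass at most $U^{-\eta}$. Then the same holds for $I=(q)$.
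\end{enumerate}
\end{proposition}

\begin{proof}
Write the finite group as $G=\prod_{p\mid q}G_p$, where $G_p$ is $\SL_2(\FF_p)$ in case (1) and $\SL_2(\FF_p)^2$ in case (2). Let $R(g)$ be $\operatorname{Sym}^{12}g$ in case (1) and $\operatorname{Sym}^{12}g\otimes\operatorname{Sym}^{12}\bar g$ in case (2). Put $\nu=\check\mu*\mu$, where $\check\mu(g)=\mu(g^{-1})$.

\emph{Step 1. If $\Delta\le\Gamma$ and $R|_\Delta$ is reducible, then $\nu^{*\ell}(\Delta)\le(2U^{-\eta})^\ell$.}
If $\Delta$ is amenable, then $\mu$ has norm $\|\reg(\mu)\|$ on $\ell^2(\Delta\backslash\Gamma)$ and we are done. Otherwise, as $\Delta$ is not Zariski dense, we are in case (2) and $\Delta$ preserves a circle. Let $\mathcal X$ be the $\Gamma$-orbit of that circle. We use the tensor square, as in Nevo's transfer principle \cite{Nev}; see \cite{BB} for general bounds of this type. For nonnegative unit vectors $f,f'\in\ell^2(\mathcal X)$,
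\[
\Big(\sum_g\mu(g)\langle gf,f'\rangle\Big)^2\le\sum_g\mu(g)\,\langle g(f\otimes f),f'\otimes f'\rangle .
\]
The diagonal of $\mathcal X^2$ contributes at most $U^{-\eta}$ by hypothesis. Two distinct circles have amenable common stabilizer, so the rest contributes at most $\|\reg(\mu)\|$. Thus $\nu$ has norm at most $2U^{-\eta}$ on $\ell^2(\mathcal X)$.

\emph{Step 2. Escape from subgroups of $G$.}
Let $H<G$ be proper, and let $q'$ be the product of the $p$ for which its projection $H_p$ is not $G_p$. By Dickson's classification, $\operatorname{PSL}_2(\FF_p)$ is not a composition factor of any subgroup of $G_{p'}$ for $p'\ne p$. So Goursat's lemma gives $H\supset G_p$ for $p\nmid q'$. Hence $q'>1$ and $[G:H]\le q'^6$.

For $p\mid q'$, the group $H_p$ acts reducibly in $R$ over $\overline{\FF}_p$. Indeed, a proper subgroup of $\SL_2(\FF_p)$ is triangularizable, or has an abelian subgroup of index $2$, or has order at most $120<13^2$. If instead $H_p$ surjects onto both factors in case (2), Goursat's lemma shows that the two tensor factors of $R$ are isomorphic on $H_p$.

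Let $\Delta$ be generated by the $g\in\Gamma$ that reduce into $H$ and have $|g|\le q'^{\theta}$, where $\theta$ is a small absolute constant. The span of $R(\Delta)$ is spanned by products of at most $(\dim R)^2$ generators. The determinant formed from the entries of any $(\dim R)^2$ such products is a Gaussian integer whose norm is divisible by $q'$ and less than $q'$. So it vanishes, and $R|_\Delta$ is reducible by Burnside's theorem. For $\ell(q')=\lfloor\theta\log q'/(4\log U)\rfloor$, Step 1 gives
\[
\nu^{*\ell(q')}(gH)^2\le\nu^{*2\ell(q')}(H)\le(2U^{-\eta})^{2\ell(q')}.
\]
The largest mass of a coset does not increase under further convolution. So, for a small $\epsilon=\epsilon(\eta)\le1/48$, we have $\nu^{*\ell}(gH)<[G:H]^{-\epsilon}$ for all $\ell\ge\ell(q)$.

\emph{Step 3.}
Applying the flattening theorem $O_\eta(1)$ times gives $\ell\ll_\eta\log q/\log U$ with $\|\nu^{*\ell}\|_2\le|G|^{-1/2+\epsilon}$. After reducing $q$, we may assume that $\pi$ is nontrivial on each $G_p$. Then $\dim\pi\ge\prod(p-1)/2\ge q^{1/2}$. As in \cite{SX,BG}, Plancherel's formula gives
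\[
q^{1/2}\|\pi(\mu)\|^{4\ell}\le|G|^{2\epsilon}\le q^{1/4}.\qedhere
\]
\end{proof}

Let $q_z$ be the product of the odd primes up to $z$. Call $x\in\Omega_q$ a \emph{twin} if $x_1x_2$ is prime to $q$. Let $P$ denote multiplication by the indicator function of the twins.

\begin{proposition}\label{prop:key}
There is $c_0\in(0,1)$ such that the following holds for large $U$. If $S$ is any set of words of norm at most $U$, and $z$ is large in terms of $U$, then
\[
\|\rho(S)P\|_{L^2(\Omega_{q_z})}\ll U^{-c_0}(|S|+U).
\]
\end{proposition}

\begin{proof}
Replacing a modulus by a multiple can only decrease this norm, as one sees by taking $L^2$ norms along fibres. So we may divide $S$ into parts and choose a modulus for each part. By Lemma~\ref{lem:words}(3), we may assume that all words of $S$ have at most $U^{1/4}$ letters. We may also assume that their lengths have the same parity.

Let $S'\subset S$ have $|S'|\ge U^{11/12}$, and pick $w_0\in S'$. Lift the uniform measure on $w_0^{-1}S'$ to a measure $\mu$ on $\Gamma$, supported on $|g|\le U^2$. The words of even length form a free group. Haagerup's inequality \cite{Haa} states that $\|\reg(f)\|\le(n+1)^{3/2}\|f\|_2$ for $f$ supported in the ball of radius $n$ in a free group. It gives
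\[
\|\reg(\mu)\|\ll U^{3/8}|S'|^{-1/2}\le U^{-1/12}.
\]
So we may apply Proposition~\ref{prop:BG} with $U^2$ in place of $U$ and $\eta=1/50$. Note that $\|\rho(S')P\|=|S'|\,\|\rho(\mu)P\|$.

For as long as possible, remove from $S$ a subset $S'$ of size at least $U^{11/12}$ all of whose elements take some vector $D_0$ with $Q(D_0)>0$ to the same vector $D$. If at most $U^{23/24}$ words remain, we bound their contribution trivially. Otherwise they satisfy the hypothesis of Proposition~\ref{prop:BG}(2). The group $\SL_2(\ZZ[i]/q)$ is transitive on $\Omega_q$, and we can make the density of twins as small as we like. So $\|\rho(\mu)P\|\le2U^{-\eta'}$ for a suitable $q$.

Now consider a removed set $S'$. The support of $\mu$ fixes $D$ and generates a nonamenable group. The fixed space of this group is therefore a line, so we may take $D\in\ZZ^4$. Let $p\equiv1\pmod4$ be large. Then $\Omega_p\cong\mathbb P^1\times\mathbb P^1$, and the stabilizer $K_p$ of $D$ in $\SL_2(\FF_p)^2$ is the graph of an automorphism of $\SL_2(\FF_p)$. Its orbits on $\Omega_p$ are the conic orthogonal to $D$ and the complement of that conic. By Proposition~\ref{prop:BG}(1),
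\[
\|\rho(\mu)P\|\le U^{-\eta'}+\alpha^{1/2},
\]
where $\alpha$ is the largest density of twins in an orbit of $\prod_{p\mid q}K_p$.

For some $j\in\{1,2\}$ the plane $x_j=0$ is not $D^\perp$. Let $\Delta_0$ be the discriminant of $Q$ on the rank two lattice in which these planes meet. If $\Delta_0\neq0$, use only primes $p\equiv1\pmod{4|\Delta_0|}$. Then the two conics meet in one or two points of $\Omega_p$. So $x_j$ vanishes with probability at least $1/(2p)$ on each orbit of $K_p$. The sum of $1/p$ over our primes diverges, so $\alpha$ can be made arbitrarily small. Summing over the parts finishes the proof.
\end{proof}

\section{Paths in a prime component}\label{sec:paths}

\subsection{Pieces and runs}
A cut in a reduced word is a \emph{switch} if the letter just before it is odd, and the next odd letter exists and is different. A \emph{checkpoint} is a clean switch. A \emph{piece} is a word that omits an odd letter or uses only odd letters.

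\begin{lemma}\label{lem:pieces}
The checkpoints of a reduced word cut it into pieces.
\end{lemma}

\begin{proof}
Suppose that one of the segments contains $1$, $2$ and an even letter. It has an interior switch. This switch is not clean, so it has the form $12\,|\,12$ or $21\,|\,21$. The maximal stretch of odd letters around it in the segment is adjacent to an even letter. Up to symmetry this gives $31\,|\,2$ or $1\,|\,23$, which is an interior checkpoint.
\end{proof}

Fix parameters $Y_0$ and $z$. A word $w$ is \emph{sifted from} $x\in\Omega_{q_z}$ if $x\cdot w'$ is a twin for every switch $w=w'w''$. A piece is \emph{short} if it has norm at most $Y_0$ or uses only odd letters. A \emph{run from} $x$ is a word, possibly empty, that is sifted from $x$ and can be cut cleanly into short pieces, each starting and ending at a twin.

\begin{proposition}\label{prop:runs}
There is an absolute $c_1\in(0,1)$ with the following property. Let $Y_0$ be arbitrary and $z$ large in terms of $Y_0$. Let $K_U(x,x')$ be the number of runs $w$ from $x$ with $x\cdot w=x'$ and $\|w\|\le U$. Then the matrix $K_U$ has norm $O(U^{1-c_1})$ on $L^{100}(\Omega_{q_z})$. The implied constant does not depend on $Y_0$ or $z$.
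\end{proposition}

\begin{proof}
Let $\mathcal W_z$ be the set of words sifted from some point of $\Omega_{q_z}$. It is closed under taking subwords, and it shrinks as $z$ grows. Let $\sigma_z$ be the abscissa of convergence of $\sum_{w\in\mathcal W_z}\|w\|^{-s}$, and put
\[
\sigma=\max\big(1,\lim_{z\to\infty}\sigma_z\big),\qquad \epsilon=c_0/200.
\]
Fix $z_0$ with $\sigma_{z_0}<\sigma+\epsilon$.

Let $U_0$ be a large constant. A \emph{block} is a word of $\mathcal W_{z_0}$, of norm at least $U_0$, that consists of a word of norm less than $U_0$ followed by a piece. Let $\mathcal B$ be a set of blocks and let $s\in[\sigma-\epsilon,2]$ satisfy $\sum_{b\in\mathcal B}\|b\|^{-s}<\infty$. Consider the operator
\[
L=\sum_{b\in\mathcal B}\|b\|^{-s}P\rho(b)P\quad\text{on }L^{100}(\Omega_{q_z}).
\]
There are $O(U^{\sigma+\epsilon})$ blocks with norm in $[U,2U)$. Interpolate between Proposition~\ref{prop:key} and the trivial bound on $L^\infty$. For large $z$, these blocks contribute $O(U^{\sigma+\epsilon-c_0/50-s})=O(U^{-2\epsilon})$ to $\|L\|$. By dominated convergence, $\limsup_{z\to\infty}\|L\|\ll U_0^{-2\epsilon}$. We can therefore fix $U_0$, independently of $\mathcal B$ and $s$, so that
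\begin{equation}\label{eq:contract}
\|L\|\le\kappa^2/2\quad\text{for all $z$ large in terms of $\mathcal B$ and $s$.}
\end{equation}

Suppose that $\sigma>1$. Let $\mathcal B$ consist of all blocks and take $\max(1,\sigma-\epsilon)<s<\sigma$. The required series converges by Lemma~\ref{lem:words}(3). Group the pieces of a word of $\mathcal W_z$ greedily. This cuts it, at checkpoints, into a piece, some number $m$ of blocks, a word of norm less than $U_0$, and a piece. By Lemma~\ref{lem:words}(2),
\[
\sum_{w\in\mathcal W_z}\|w\|^{-s}\ll_{s,z}\sum_{m\ge0}\kappa^{-2m}\langle L^m1,1\rangle<\infty .
\]
This contradicts $\sigma_z\ge\sigma>s$. So $\sigma=1$.

Now take $s=1-\epsilon$, and let $\mathcal B$ consist of the blocks that are a word of norm less than $U_0$ followed by a short piece. The series converges because $s>1/2$. Every run can be cut cleanly into such blocks, each joining two twins, followed by a word of norm less than $U_0$. Hence, entry by entry,
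\[
U^{-s}K_U\le\sum_{m\ge0}(\kappa^{-2}L)^m\sum_{\|w\|<U_0}\rho(w).
\]
By \eqref{eq:contract} the right side has norm $O(1)$. Take $c_1=\epsilon$.
\end{proof}

\subsection{Reduction to chains}
\begin{definition}\label{def:chain}
A \emph{chain} from a quadruple of the packing is a tuple $(w_0,h_1,w_1,\dots,h_n,w_n)$ of words with the following properties.
\begin{enumerate}
\item The concatenation is reduced and leads away from the root, and all the cuts are clean.
\item Each $w_i$ is a run from the quadruple at which it starts.
\item Each $h_i$ has norm greater than $Y_0$, omits an odd letter $k_i$, and ends with the other odd letter. Both odd curvatures are prime at the end of $h_i$.
\item For $i<n$, the first odd letter after $h_i$ is $k_i$.
\end{enumerate}
We call the $h_i$ the \emph{long steps}. The norm of a chain is the norm of its concatenation.
\end{definition}

\begin{theorem}\label{thm:chains}
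There are absolute constants $Y_0$, $z$ and $B_0$ such that the chains $w$ from any given quadruple satisfy $\sum_{\|w\|\le X}\|w\|^{-1}\ll(\log X)^{B_0}$ for $X\ge2$.
\end{theorem}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:chains}]
The quadruples that contain a given circle form a subtree, and the subtrees of tangent circles meet. So the union of these subtrees over $\Ppr$ is a subtree $\mathcal T$, and every swap along an edge of $\mathcal T$ keeps some circle of $\Ppr$. Each circle of $\Pth$ lies in a quadruple of $\mathcal T$. It therefore lies in the vertex of $\mathcal T$ nearest the root, or is born at another vertex of $\mathcal T$. By Lemma~\ref{lem:words}(1), it suffices to count the words $w$ of norm $O(X)$ that lead from this top vertex into $\mathcal T$.

At a switch of such a word, both odd circles belong to $\Ppr$. Indeed, one is kept by the odd letter before the switch, and the other by the next odd letter. Write
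\[
w=w'\,e_1\,e_2\,w''\,e_3 .
\]
Here $w'$ is the longest prefix of norm at most $Cz$, the pieces $e_1,e_2$ end at the next two checkpoints, and the piece $e_3$ begins at the last checkpoint. Some factors may be empty. Circles born after $w'$ have curvature greater than $z$. So at every switch from the end of $e_2$ onwards, both odd curvatures are primes greater than $z$. By Lemma~\ref{lem:pieces}, $w''$ is then a chain, whose long steps are its pieces that are not short.

The norm of $w$ is $\gg$ the product of the norms of the five factors. The sum of $\|e\|^{-1}$ over pieces of norm $O(X)$ is $O(\log X)$. So $\sum\|w\|^{-1}\ll(\log X)^{B_0+3}$, and we may take $B=B_0+3$.
\end{proof}

\section{Sieving the long steps}\label{sec:long}

From now on $Y_0$ is large. Implied constants do not depend on $Y_0$ or $z$ unless indicated.

\subsection{One step}
\begin{lemma}\label{lem:step}
Let $\{k,k'\}=\{1,2\}$, let $u$ be large, and let $1\le A\le u^{1/10}$. Put $y=e^{u/100}$ and $Z=e^{Au}$. Let $q$ be the product of all but $O(u^2)$ of the primes in $(y,Z]$. For a quadruple $v$ of the packing, consider the $h\in\Ap_k$ with $\|h\|<e^{u+1}$, and write $b=(v\cdot h)_{k'}$.
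\begin{enumerate}
\item There are $O(e^u/u)$ such $h$ for which $b$ has no odd prime factor up to $y$.
\item There is a function $\Psi\ge0$ on $\Omega_q$, independent of $v$, of level $Z^4$ and mean $O(e^{-u/4})$, with the following property. If $\Psi(v)\le1$, there are $O(e^u/(Au))$ such $h$ for which $b$ has no odd prime factor up to $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\mu,T,\Pi$ from Lemma~\ref{lem:selberg}, so that $\|T-\Pi\|\ll y^{-25}$. Let $\nu_1(n)=\sum_{d\mid n}\lambda_d$ be the majorant for the odd primes up to $y$, and $\nu_2$ the majorant for the primes dividing $q$.

The function $F_1(x)=\nu_1(x_{k'})$ has level $y^2$ and is at most $y^2$. By \eqref{eq:density} we have $\Pi F_1\ll1/u$ everywhere. By \eqref{eq:level}, $|TF_1-\Pi F_1|\ll y^{-19}$. This proves (1).

For (2), put $F(x)=\nu_2(x_{k'})$ on $\Omega_q$. Then $\Pi F\ll1/A$ everywhere, and
\[
\|F\|_2^2\le\prod_{p\mid q}\Big(1+\frac3{p-1}\Big)\ll A^3 .
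\]
For $d$ in the support of $\lambda$, let $G_d$ be the image of $\Ap_k$ in $\operatorname{GL}_4(\ZZ/d)$. It has order at most $2d^3$. For $\gamma\in G_d$ define
\[
\phi_{d,\gamma}(x)=\sum_{h\equiv\gamma\ (d)}\mu(h)F(x\cdot h)-\frac{\Pi F(x)}{|G_d|},
\qquad\text{and put}\quad \Psi=y^{10}\sum_{d,\gamma}\phi_{d,\gamma}^2 .
\]
Each $\phi_{d,\gamma}$ has level $Z^2$. Lemma~\ref{lem:selberg}, applied to the function $1_\gamma\otimes F$ on $G_d\times\Omega_q$, gives $\|\phi_{d,\gamma}\|_2\ll y^{-25}\|F\|_2$. There are $O(y^8)$ pairs $(d,\gamma)$. So $\Psi$ has mean $O(y^{-32}A^3)=O(e^{-u/4})$. If $\Psi(v)\le1$, then $\sum|\phi_{d,\gamma}(v)|\ll1/y$ by Cauchy--Schwarz. Expanding $\nu_1$, we get
\[
\sum_h\mu(h)\nu_1(b)\nu_2(b)=\Pi F_1(v)\,\Pi F(v)+O(1/y)\ll\frac1{Au}.\qedhere
\]
\end{proof}

\subsection{The preceding steps}
The \emph{type} of a chain consists of $n$, the letters $k_i$, and the integers
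\[
r_i=\lfloor\log\|w_i\|\rfloor,\qquad u_i=\lfloor\log\|h_i\|\rfloor .
\]
Fix a starting quadruple and a type. Put
\[
t_i=u_1+\dots+u_i,\qquad A_i=\min\big(u_i^{1/10},(t_i/u_i)^{1/5}\big).
\]
Since $Y_0$ is large, Lemma~\ref{lem:words} shows that the chain up to the end of $h_i$ has norm at least $e^{t_i/2}$, and that the prime born there exceeds $e^{t_i/2}$. So by Lemma~\ref{lem:step}(1),
\begin{equation}\label{eq:basic}
\text{given the chain before $h_i$, there are at most $C_1e^{u_i}/u_i$ choices for $h_i$.}
\end{equation}

Let $A_0\ge10^4$ be an absolute constant, chosen later, and suppose that $A_i\ge A_0$. The \emph{window} $W_i=\{j_0,\dots,i-1\}$ is the shortest such interval with $\sum_{j\in W_i}u_j\ge A_i^4u_i$. It exists because $t_i\ge A_i^5u_i$.

\begin{lemma}\label{lem:window}
Write $A=A_i\ge A_0$, $u=u_i$ and $W=W_i$. Suppose that $|W|\le A^7$ and $\sum_{j\in W}r_j\le u$. Fix the chain before $h_{j_0}$, and put
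\[
N_W=\Big(\max_{j\in W}u_j\Big)^{-1}\prod_{j\in W}Ce^{u_j+2r_j}.
\]
Then there are at most $N_W$ choices for $(h_j,w_j)_{j\in W}$. For all but $e^{-u/5}N_W$ of them, there are only $O(e^u/(Au))$ choices for $h_i$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:basic} and Lemma~\ref{lem:words}(3). Let $y$ and $Z$ be as in Lemma~\ref{lem:step}. The prime born at the end of $h_i$ exceeds $Z$. So we must show that $\Psi\le1$ at the start of $h_i$ for most choices. We may let the primes omitted from $q$, and hence $\Psi$, depend on any words that we hold fixed.

\emph{Case 1: the longest step $h_j$ of the window has $u_j\ge100Au$.}
Fix all other words of the window. Let $v$ be the quadruple at which $h_j$ starts, and let $g$ be the word between $h_j$ and $h_i$. Omit the prime $v_{k_j}$ from $q$. Put $y'=e^{u_j/100}\ge Z$, and let $\nu$ be the majorant for the primes in $(Z,y']$. With $k'$ the odd letter other than $k_j$, put
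\[
F(x)=\nu(x_{k'})\Psi(x\cdot g).
\]
The number of exceptional $h_j$ is $O(e^{u_j}TF(v))$, where $T$ and $\Pi$ now belong to $k_j$ and $u_j$.

The function $F$ has level $y'^6$, and $\|F\|_2\ll y'^2Z^8\le y'^{10}$ by \eqref{eq:level}. So $|TF-\Pi F|\ll y'^{12-25+10}=y'^{-3}$. The two factors of $F$ involve disjoint sets of primes, so $\Pi F(v)$ is the product of their averages over the orbit of $v$. The first average is $O(Au/u_j)$. Since $v_{k_j}$ is prime to $q$, the orbit of $v$ has density $\gg1/A$ in $\Omega_q$, so the second average is $O(Ae^{-u/4})$. Hence $TF(v)\ll e^{-u/5}/u_j$, as required.

\emph{Case 2: $u_j<100Au$ for all $j\in W$.}
Arrange these $u_j$ in decreasing order as $u_{(1)},u_{(2)},\ldots$. There is $m\ge A^2$ with $u_{(m)}\ge A^2u/m$, since otherwise
\[
\sum_{j\in W}u_j\le100A^3u+A^2u(1+7\log A)<A^4u .
\]
Take the $m$ longest steps in their order in the chain. Pair the first with the second, the third with the fourth, and so on. This gives at least $m/3$ pairs. Fix all words of the window except the paired steps.

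Let $h_j,h_{j'}$ be a pair, and $g$ the fixed word between them. We claim that the linear forms $x_{k_j}$ and $(x\cdot g)_{k_{j'}}$ are not proportional. They have the same nonzero length for the form dual to $Q$, so they could only agree up to sign. Evaluating at $(1,1,1,1)$ would then show that $g$ omits $k_{j'}$, and hence that $k_j=k_{j'}$. This is excluded by Definition~\ref{def:chain}(4). So the two forms have a nonzero $2\times2$ minor, of size $O(\|g\|)$. Omit its prime factors from $q$. Over all pairs we omit $O(u^2)$ primes.

For $p\mid q$, the two forms cut out conics with at most two common points. The indicator functions of these conics therefore have correlation at most $2/(p-1)$ in absolute value. Take the tensor product over $p\mid q$. On functions of mean zero on $\Omega_q$ we get $\|\Pi_j\rho(g)\Pi_{j'}\|\ll1/y$, where subscripts indicate the step. Hence, on the same space,
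\[
\|T_j\rho(g)T_{j'}\|\ll e^{-u_j/4}+e^{-u_{j'}/4}+e^{-u/100}\ll e^{-A^2u/(100m)} .
\]

Let $L$ be the product, in order, of the operators $T_j$ for the paired steps and the operators $\rho(\cdot)$ for the fixed words. It preserves levels, and has norm at most $C^me^{-A^2u/300}$ on functions of mean zero. Recall that $m\le A^7\le u^{7/10}$ and $A\ge10^4$. By \eqref{eq:level},
\[
\|L\Psi\|_\infty\le\big(1+Z^{16}C^me^{-A^2u/300}\big)\|\Psi\|_1\ll e^{-u/4}.
\]
The number of exceptional choices of the paired steps is at most $\|L\Psi\|_\infty\prod Ce^{u_j}$, the product being over those steps. This suffices, because $\max_{j\in W}u_j\le u^2$.
\end{proof}

\section{The upper bound}\label{sec:upper}

\subsection{Chains of a given type}
Let $z$ be large enough for Proposition~\ref{prop:runs}, and write $\Omega=\Omega_{q_z}$.

\begin{proposition}\label{prop:type}
The number $N$ of chains of a given type from a given quadruple satisfies
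\[
N\le|\Omega|\prod_{i=0}^nCe^{(1-c_1/2)r_i}\ \prod_{i=1}^n\frac{e^{u_i}}{u_i}\cdot\frac{\min(u_i,|\Omega|)^{1/100}}{A_i^{1/2}} .
\]
\end{proposition}

\begin{proof}
Choose one of these chains uniformly at random. Write $\Ent$ for Shannon entropy, and ``past'' for all the earlier words of the chain. Then
\begin{equation}\label{eq:chainrule}
\log N=\sum_{i=0}^n\Ent(w_i\mid\text{past})+\sum_{i=1}^n\Ent(h_i\mid\text{past}).
\end{equation}
Define $G_i$ by
\[
\Ent(h_i\mid\text{past})=\log(C_1e^{u_i}/u_i)-G_i .
\]
By \eqref{eq:basic}, $G_i\ge0$.

\emph{Step 1. The runs.}
Let $x_i,x_i'\in\Omega$ be the reductions of the quadruples at the start and end of $w_i$, and let $f,f'$ be their probability mass functions. Give a pair $(x,w)$ the weight $f(x)^{99/100}f'(x\cdot w)^{1/100}$. By H\"older's inequality and Proposition~\ref{prop:runs}, the possible values of $(x_i,w_i)$ have total weight $O(e^{(1-c_1)r_i})$. Jensen's inequality gives
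\[
\Ent(x_i,w_i)\le(1-c_1)r_i+O(1)+\tfrac{99}{100}\Ent(x_i)+\tfrac1{100}\Ent(x_i').
\]
The past determines $x_i$, so
\[
\Ent(w_i\mid\text{past})\le(1-c_1)r_i+O(1)+\tfrac1{100}\big(\Ent(x_i')-\Ent(x_i)\big).
\]
Next, $x_i=x_{i-1}'\cdot h_i$, so $\Ent(x_i)\ge\Ent(x_i\mid h_i)=\Ent(x_{i-1}'\mid h_i)$. Therefore
\[
\Ent(x_{i-1}')-\Ent(x_i)\le\Ent(h_i)-\Ent(h_i\mid x'_{i-1})\le\log u_i+G_i+O(1).
\]
The left side is also at most $\log|\Omega|$. Inserting these bounds in \eqref{eq:chainrule} gives
\begin{multline}\label{eq:step1}
\log N\le\log|\Omega|+O(n+1)+(1-c_1)\sum_i r_i\\
+\sum_i\Big(u_i-\log u_i+\tfrac1{100}\log\min(u_i,|\Omega|)-\tfrac{99}{100}G_i\Big).
\end{multline}

\emph{Step 2. If $A_i\ge A_0$, then}
\begin{equation}\label{eq:local}
G_i\ge\log A_i-O(1)-O(A_i^{-6})\sum_{j\in W_i}(1+G_j+r_j),
\end{equation}
\emph{with constants independent of $A_0$.}
Use the notation of Lemma~\ref{lem:window}. If $|W|>A^7$ or $\sum_Wr_j>u$, the right side is negative and there is nothing to prove. Otherwise, let $\beta$ be the probability that the window is one of the exceptional choices in that lemma. The lemma and \eqref{eq:basic} give $G_i\ge(1-\beta)\log A-O(1)$.

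Consider the entropy of the window given the chain before $h_{j_0}$. By the lemma it is at most $\log N_W+\log2-\beta u/5$. By the chain rule it is at least $\sum_{W}(u_j-\log u_j-G_j-O(1))$. Every step of the window except the longest has $u_j\le A^4u\le u^2$, and the term $\log u_j$ for the longest cancels against $N_W$. Hence
\[
\beta u\ll\sum_{j\in W}(G_j+r_j+\log u).
\]
Since $(\log A)(\log u)/u\ll A^{-6}$, this proves \eqref{eq:local}.

\emph{Step 3. Summing over the windows.}
Fix $j$ and $A\ge A_0$, and consider the $i$ with $j\in W_i$ and $A\le A_i<2A$. By the minimality of $W_i$,
\[
t_i-t_j\le(A_i^4+1)u_i\le t_i/2 .
\]
So $t_i\asymp t_j$, and either $u_i\asymp A^{10}$ or $u_i\asymp t_j/A^5$. In each case the $u_i$ are comparable to one another, so the displayed inequality leaves room for only $O(A^4)$ values of $i$. Summing over dyadic $A$ gives $\sum_{i:\,j\in W_i}A_i^{-6}\ll A_0^{-2}$.

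Fix $A_0$ large and sum \eqref{eq:local} over $i$, using $G_i\ge0$ when $A_i<A_0$. We obtain
\[
\tfrac32\sum_iG_i\ge\sum_i\log A_i-\tfrac{c_1}2\sum_ir_i-O(n).
\]
Together with \eqref{eq:step1}, this proves the proposition.
\end{proof}

\subsection{Putting it together: proof of Theorem~\ref{thm:chains}}
A chain of a given type has norm at least $\kappa^{2n}\exp(\sum r_i+\sum u_i)$. If its norm is at most $X$, then $t_n\le2\log X$. Apply Proposition~\ref{prop:type}, sum over the $r_i$ and $k_i$, and use $A_i^{-1/2}\le u_i^{-1/20}+(u_i/t_i)^{1/10}$. With $u_0=\lfloor\log Y_0\rfloor$, we get
\begin{equation}\label{eq:sum}
\sum_{\|w\|\le X}\|w\|^{-1}\ll_z1+\sum_{n\ge1}\ \sum_{\substack{u_1,\dots,u_n\ge u_0\\ t_n\le2\log X}}\ \prod_{i=1}^nJ(u_i,t_i),
\end{equation}
where
\[
J(u,t)=Cu^{-26/25}+C|\Omega|\,u^{-9/10}t^{-1/10}.
\]
For all $t>0$ and $B_0\ge1$,
\[
\sum_{u\ge u_0}J(u,t+u)\Big(\frac t{t+u}\Big)^{B_0}\ll u_0^{-1/25}+|\Omega|\int_0^\infty\frac{dx}{x^{9/10}(1+x)^{B_0}} .
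\]
Choose $Y_0$ large, then $z$, and then $B_0$, so that the left side is at most $1/2$. Insert the factor $(2\log X/t_n)^{B_0}\ge1$ in \eqref{eq:sum} and drop the condition on $t_n$. Summing over $u_n,u_{n-1},\dots,u_2$ in turn bounds the double sum by
\[
(2\log X)^{B_0}\sum_{n\ge1}2^{1-n}\sum_{u\ge u_0}J(u,u)u^{-B_0}\ll(\log X)^{B_0}.
\]
This proves Theorem~\ref{thm:chains}. \qed

\section{The lower bound}\label{sec:lower}

In this section $\ell$ is a prime, $\ell\sim N$ means $N<\ell\le2N$, and $y$ is a large absolute constant. Call an integer \emph{rough} if it is $2$ modulo $8$ and has no odd prime factor up to $y$.

\subsection{The neighbours of one circle}
Let $E\in\Ppr$ have curvature $p>y$, and let $v$ be a quadruple with $E$ in the first position. The matrix $M_v$ is primitive of rank one, and $\ZZ[i]$ is a principal ideal domain. So Sarnak's form is $|\xi|^2$ on a lattice $\Lambda_E\subset\ZZ[i]$ of index $p$ that generates the unit ideal. Thus $\Lambda_E=\ZZ\zeta+p\ZZ[i]$ for some $\zeta$ prime to $p$. The neighbours of $E$ correspond to the primitive vectors $\pm\xi\in\Lambda_E$ and have curvatures $|\xi|^2-p$. The lattice determines the packing and the circle up to isometry, so each lattice arises from $O(1)$ circles of $\Ppr$.

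Let $r_E(n)$ be the number of $\xi\in\Lambda_E$ with $|\xi|^2=n+p$ if $n+p$ is rough and $p\nmid n$, and let it be $0$ otherwise. The group $\mathcal G=(\ZZ[i]/p)^\times/\FF_p^\times$ is cyclic of order $p\pm1$. When $n+p$ is rough and $p\nmid n$,
\[
r_E(n)=\frac1{|\mathcal G|}\sum_{\psi\in\widehat{\mathcal G}}\overline{\psi}(\zeta)\,r_\psi(n+p),\qquad r_\psi(m)=\sum_{|\xi|^2=m}\psi(\xi).
\]
Write $r_E=r_E^0+e_E$, where $r_E^0$ is the term of the principal character.

\begin{lemma}\label{lem:principal}
Let $N\ge p^{100}$ be large in terms of $y$.
\begin{enumerate}
\item We have $\sum_{\ell\sim N}r_E^0(\ell)\gg N/(p\log y\log N)$. If $N$ is large in terms of $p$, this remains true with the Legendre symbol $(\ell/p)$ prescribed.
\item Imprimitive vectors contribute $O(N/(py\log N))$ to $\sum_{\ell\sim N}r_E(\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use the following case of \cite[Theorem 2.1]{ABL}. For fixed $d$, reduced classes $a_0,a_1$ modulo $d$, $0<|a|\le x$ and $V\le x^{1/2}$,
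\[
\sum_{\substack{q\le V,\ (q,a)=1\\ q\equiv a_0\,(d)}}\Big(\sum_{\substack{n\le x,\ n\equiv a\,(q)\\ n\equiv a_1\,(d)}}\Lambda(n)-\frac x{\varphi(qd)}\Big)\ll_d\frac x{(\log x)^{20}} .
\]
Let $d$ be $8$ times the product of the odd primes up to $y$. Then $\ell+p$ is rough for a proportion $\gg1/\log y$ of the reduced classes $\ell$ modulo $d$. For such $\ell$ put $m=(\ell+p)/2$, and let $\chi$ be the nontrivial character modulo $4$. Unless $m$ is a square, the number of $\xi\in\ZZ[i]$ of norm $\ell+p$ is $8\sum\chi(q)$, summed over $q\mid m$ with $q<\sqrt m$.

Divide $(N,2N]$ into intervals of length about $N/(\log N)^5$, and replace $\sqrt m$ by a constant on each. The total error is $O(N/(\log N)^4)$. The quoted theorem then shows that each class contributes
\[
(8+o(1))\frac{N}{\varphi(d)\log N}\sum_{(q,dp)=1}\frac{\chi(q)}{\varphi(q)} .
\]
The series equals $\prod_{\ell\nmid dp}(1+\chi(\ell)/\ell+O(\ell^{-2}))$, which is $\gg1$. To prescribe $(\ell/p)$, replace $d$ by $dp$.

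(2) An imprimitive vector has the form $k\xi$ with $\xi\in\Lambda_E$ and $k>y$ a prime other than $p$. For $k\le N^{1/4}$, the sieve of Section~\ref{sec:sieve} shows that $k^2|\xi|^2-p$ is a prime $\ell\sim N$ for $O(N/(k^2p\log N))$ vectors $\xi$. Larger $k$ contribute $O(N^{3/4})$ in total.
\end{proof}

We fix $y$ so large that the bound in (2) is a small fraction of the bounds in (1).

\begin{lemma}\label{lem:fixed}
If $N$ is large in terms of $E$, then $E$ has $\gg N/(p\log N)$ neighbours of prime curvature $\ell\sim N$.
\end{lemma}

\begin{proof}
The quadratic character of $\mathcal G$ is $\xi\mapsto(|\xi|^2/p)$. So the two real characters together contribute $2r_E^0(\ell)$ for one value of $(\ell/p)$, and $0$ for the other. By Lemma~\ref{lem:principal}, it suffices to show that $\sum_{\ell\sim N}|r_\psi(\ell+p)|=o(N/\log N)$ when $\psi^2\ne1$.

We may assume $\psi(i)=1$, since otherwise $r_\psi=0$. Then $F=|r_\psi|/4$ is multiplicative and bounded by the divisor function. For such $F$, \cite[Theorem 3]{NT} (see also \cite{Pol}) gives
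\[
\sum_{\ell\sim N}F(\ell+p)\ll_p\frac N{(\log N)^2}\exp\Big(\sum_{\ell\le N}\frac{F(\ell)}\ell\Big).
\]
We have $F(\ell)=2|\operatorname{Re}\psi(\varpi)|$ if $\ell=\varpi\bar\varpi$ splits, and $F(\ell)=0$ if $\ell$ is inert. The values $\psi(\varpi)$ equidistribute in a group of roots of unity of order at least $3$. So $F(\ell)$ has mean less than $1$, and the claim follows.
\end{proof}

\subsection{A second moment}
The \emph{mass} $\mass$ of a set of circles is the sum of their reciprocal curvatures. An \emph{$X$-family} is a subset of $\Ppr$ with curvatures in $[\exp\sqrt{\log X},X]$, none repeated more than $(\log X)^{B+5}$ times. By the upper bound already proved, its mass is $O((\log X)^{B+1})$.

\begin{lemma}\label{lem:variance}
There is an absolute $K_0\ge100$ with the following property. If $X$ is large, $\mathcal F$ is an $X$-family of mass $\mass\ge1$, and $X^{K_0}\le N\le X^{\log X}$, then
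\[
\sum_{\ell\sim N}\Big|\sum_{E\in\mathcal F}e_E(\ell)\Big|^2\ll\mass\,(\log\log X)\frac N{\log N}.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the majorant for the primes in $(y,N^\eta]$, with $\eta>0$ a small absolute constant. Replace the sum over primes by the sum over $n\sim N$ weighted by $\nu(n)$, and expand the square.

\emph{Distinct curvatures $p\ne p'$.}
For $q\le N^{2\eta}$, we must sum $\psi(\xi)\overline{\psi'}(\xi')$ over the solutions of
\[
|\xi|^2-p=|\xi'|^2-p'=n\sim N,\qquad q\mid n,
\]
subject to the roughness conditions. The integer matrix
\[
\begin{pmatrix}\operatorname{Re}(\xi+\xi')&\operatorname{Im}(\xi'-\xi)\\ \operatorname{Im}(\xi+\xi')&\operatorname{Re}(\xi-\xi')\end{pmatrix}
\]
has determinant $p-p'$, and the squares of its entries sum to $4n+2p+2p'$. All other conditions are congruences to a modulus $q_1\ll qpp'$. The matrices of determinant $p-p'$ form $O(X^2)$ orbits under $\SL_2(\ZZ)$. By Selberg's bound, in its lattice point form \cite{Sel,GN}, the matrices of each orbit in our range are equidistributed over the corresponding orbit of $\SL_2(\ZZ/q_1)$. The error is $O((Xq_1)^CN^{1-\theta})$ for an absolute $\theta>0$.

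The main term is a product of local averages. At $p$ we average $\psi(\xi)$ over all solutions of $|\xi|^2-|\xi'|^2\equiv-p'\pmod p$. (If $p\mid q$, the sum is empty.) If $\psi^2\ne1$, then $\psi$ is nontrivial on the elements of norm one, and the average vanishes. If $\psi$ is quadratic, the average is $O(1/p)$, because the number of $\xi'$ is the same for all $\xi$ with $|\xi|^2\not\equiv-p'$. The same holds at $p'$. So only the pair of quadratic characters has a main term, and it is $O(1/p)$ times the main term for the principal characters. Summed over $q$, the latter is $O(N(\log N)^C)$ by divisor bounds. Altogether these terms contribute
\[
\ll\mass^2e^{-\sqrt{\log X}}N(\log N)^C+X^CN^{1-\theta+C\eta}\ll N/\log N,
\]
if $\eta$ is small and $K_0$ is large.

\emph{Equal curvatures.}
Suppose that $m$ circles of $\mathcal F$ have curvature $p$. We bound $\sum_n\nu(n)(\sum_Er_E^0(n))^2$ and $\sum_n\nu(n)(\sum_Er_E(n))^2$ separately, where $E$ runs over these circles. The first is $O((m/p)^2N(\log N)^C)$, which is negligible.

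The second counts pairs $\xi\in\Lambda_E$, $\xi'\in\Lambda_{E'}$ of equal norm prime to $p$. By unique factorization we can write $\xi=\alpha\beta$, where $\beta$ is primitive, $|\beta|\le|\alpha|$, and $\xi'$ or $\bar\xi'$ is a unit times $\alpha\bar\beta$. The circles $E,E'$ determine the class of $\beta^2$ in $\mathcal G$ up to $O(1)$ choices. So, for given $E$, the number $\beta$ lies in $O(m)$ classes. For each $\beta$, the number $\alpha$ runs over a lattice of index $p$, in a disc of area $\asymp N/|\beta|^2\gg\sqrt N$. Hence
\[
\sum_\alpha\nu(|\alpha\beta|^2-p)\ll\frac N{p\,\varphi(|\beta|^2)\log N}.
\]
Each class contains at most two primitive $\beta$ with $|\beta|^2<p$. The sum of $1/\varphi(|\beta|^2)$ over any $O(m)$ nonzero Gaussian integers is $O(\log2m)$. The $\beta$ with $|\beta|^2\ge p$ add $O(m(\log N)^2/p)=O(1)$. So the curvature $p$ contributes $O((m/p)(\log\log X)N/\log N)$. Now sum over $p$.
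\end{proof}

\subsection{Putting it together: proof of the lower bounds}
A circle outside the root touches at most three circles of smaller curvature. So counting the neighbours of a family with multiplicity loses only a constant factor.

The component is infinite \cite{F+,FHRSS}, so it contains a circle of curvature greater than $y$. By Lemma~\ref{lem:fixed}, $\Ppr$ has infinite mass. Let $K_1$ be a large absolute constant, and apply Lemma~\ref{lem:fixed} to a fixed finite set of circles of sufficiently large mass. Since $\sum_{n\sim N}r_E(n)^2\ll N\log N$, curvatures that occur more than $(\log N)^3$ times account for a proportion $o(1)$ of their prime neighbours. The remaining prime neighbours give, for all large $X$, an $X$-family with
\begin{equation}\label{eq:heavy}
\mass\ge K_1\log\log X .
\end{equation}

Now let $\mathcal F$ be any $X$-family satisfying \eqref{eq:heavy}, with $X$ large, and let $X^{K_0}\le N\le X^{\log X}$. By Lemma~\ref{lem:variance} and Cauchy--Schwarz,
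\[
\sum_{\ell\sim N}\sum_{E\in\mathcal F}e_E(\ell)\ll K_1^{-1/2}\,\frac{\mass N}{\log N}.
\]
Since $K_1$ is large, Lemma~\ref{lem:principal} shows that
\begin{equation}\label{eq:children}
\mathcal F\text{ has }\gg\mass N/\log N\text{ neighbours of prime curvature }\ell\sim N .
\end{equation}
Lemma~\ref{lem:variance} and the trivial second moment of the $r_E^0$ also give
\[
\sum_{\ell\sim N}\Big(\sum_{E\in\mathcal F}r_E(\ell)\Big)^2\ll\mass^2N\log N .
\]
So \eqref{eq:children} remains true after we discard the curvatures that occur more than $\mass(\log N)^3$ times.

Collect the remaining neighbours over dyadic ranges between $X^{K_0}$ and $X^K$. They form an $X^K$-family of mass $\gg\mass\log(K/K_0)$. For a suitable absolute $K$ this is at least $2\mass$, so the new family again satisfies \eqref{eq:heavy}. By induction there are $X_j$-families of mass at least $2^j$, where $X_j=X^{K^j}$.

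Given a large $N$, take the last $j$ with $X_j^{K_0}\le N$. The $j$th family has mass $\gg(\log N)^c$, where $c=\log2/\log K$ and the implied constant depends on the component. By \eqref{eq:children}, $C_\Ppr(2N)\gg N(\log N)^{c-1}$. Finally, a circle of curvature $p\le N^{1/100}$ has $\gg N/p$ neighbours with curvature in $(N,2N]$, by counting primitive lattice points. So $C_\Pth(2N)\gg N(\log N)^c$. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Open questions}

\begin{enumerate}
\item Is $C_\Ppr(X)=\pi(X)(\log X)^{\gamma+o(1)}$ for some $\gamma$, and is $\gamma$ the same for all components? This seems to require an asymptotic for the prime neighbours of curvature up to $p^{1+\epsilon}$ of a typical circle of curvature $p$ in the component.
\item Is $C_\Ppr(X)=o(X)$, as the data of \cite{F+} suggest?
\item It is conjectured in \cite{F+} that a prime component misses only finitely many of the prime curvatures of its packing. If $\gamma<1$, a Poisson model with mean $(\log X)^\gamma$ predicts infinitely many exceptions instead. Which prediction is right?
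\item Does Theorem~\ref{thm:main} hold for other integral Kleinian circle packings?
\end{enumerate}

\begin{thebibliography}{GLMWY}

\bibitem[ABL]{ABL} E. Assing, V. Blomer and J. Li, \emph{Uniform Titchmarsh divisor problems}, Adv. Math. 393 (2021); arXiv:2005.13915.

\bibitem[BB]{BB} O. Becker and E. Breuillard, \emph{Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks}, arXiv:2512.15364.

\bibitem[Bou]{Bou} J. Bourgain, \emph{Integral Apollonian circle packings and prime curvatures}, J. Anal. Math. 118 (2012).

\bibitem[BF]{BF} J. Bourgain and E. Fuchs, \emph{A proof of the positive density conjecture for integer Apollonian circle packings}, J. Amer. Math. Soc. 24 (2011).

\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\FF_p)$}, Ann. of Math. 167 (2008).

\bibitem[BK]{BK} J. Bourgain and A. Kontorovich, \emph{On the local-global conjecture for integral Apollonian gaskets}, Invent. Math. 196 (2014).

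\bibitem[FKL]{FKL} K. Ford, S. V. Konyagin and F. Luca, \emph{Prime chains and Pratt trees}, Geom. Funct. Anal. 20 (2010).

\bibitem[F+]{F+} H. Friedlander, E. Fuchs, P. Harris, C. Hsu, J. Rickards, K. Sanden, D. Schindler and K. E. Stange, \emph{Prime and thickened prime components in Apollonian circle packings}, arXiv:2410.00177.

\bibitem[FHRSS]{FHRSS} E. Fuchs, C. Hsu, J. Rickards, D. Schindler and K. E. Stange, \emph{Primes represented by shifted quadratic forms: on primitivity and congruence classes}, arXiv:2504.20289.

\bibitem[GN]{GN} A. Gorodnik and A. Nevo, \emph{Counting lattice points}, J. Reine Angew. Math. 663 (2012).

\bibitem[GLMWY]{GLMWY} R. L. Graham, J. C. Lagarias, C. L. Mallows, A. R. Wilks and C. H. Yan, \emph{Apollonian circle packings: number theory}, J. Number Theory 100 (2003).

\bibitem[HKRS]{HKRS} S. Haag, C. Kertzer, J. Rickards and K. E. Stange, \emph{The local-global conjecture for Apollonian circle packings is false}, Ann. of Math. 200 (2024).

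\bibitem[Haa]{Haa} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).

\bibitem[Hoo]{Hoo} C. Hooley, \emph{On the representation of a number as the sum of two squares and a prime}, Acta Math. 97 (1957).

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[KO]{KO} A. Kontorovich and H. Oh, \emph{Apollonian circle packings and closed horospheres on hyperbolic 3-manifolds}, J. Amer. Math. Soc. 24 (2011).

\bibitem[NT]{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998).

\bibitem[Nev]{Nev} A. Nevo, \emph{Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups}, Math. Res. Lett. 5 (1998).

\bibitem[Pol]{Pol} P. Pollack, \emph{Nonnegative multiplicative functions on sifted sets, and the square roots of $-1$ modulo shifted primes}, Glasg. Math. J. 62 (2020).

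\bibitem[Sar]{Sar} P. Sarnak, \emph{Letter to J. Lagarias about integral Apollonian packings}, 2007.

\bibitem[SX]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).

\bibitem[Sel]{Sel} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965).

\bibitem[Tao]{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).

\bibitem[Var]{Var} P. P. Varj\'u, \emph{Expansion in $\SL_d(\mathcal O_K/I)$, $I$ square-free}, J. Eur. Math. Soc. 14 (2012); arXiv:1001.3664.

\end{thebibliography}

\end{document}
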